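\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[matrix,arrow]{xy}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\mumu}{\boldsymbol{\mu}}
\newcommand{\WE}{\mathrm{W}(\mathrm{E}_6)}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Prym}{Prym}
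\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}

\title[Ruledness of the moduli space of abelian fivefolds]
{Burkhardt group, quadric threefolds,\\ and ruledness of the moduli space of abelian fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space $\cA_5$ of principally polarized abelian fivefolds is ruled.
It is birational to $Z\times\P^1$, where $Z$ is the quotient of the space of quadrics in $\P^4$
by the Burkhardt group and projective duality. The Prym map $\cR_6\to\cA_5$ is birationally
the product of a cover of $Z$ with the identity of $\P^1$.
We also show that $Z\times\P^4$, and hence $\cA_5\times\P^3$, is rational.
The rationality of $\cA_5$ itself is not settled.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{section:intro}

Consider the coarse moduli space $\cA_g$ of principally polarized complex abelian varieties of dimension $g$.
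It is rational for $g\leqslant 3$, see~\cite{Igusa,Katsylo}, and it is not uniruled for $g\geqslant 6$,
see~\cite{DSS} and the references there.
In the two remaining cases it is unirational. For $g=4$ this is due to Clemens~\cite{Clemens},
and for $g=5$ to Donagi~\cite{Donagi84}, Mori and Mukai~\cite{MoriMukai}, and Verra~\cite{Verra84}.
Whether $\cA_4$ and $\cA_5$ are rational is an old open problem.

Recall that a variety is {\sf ruled} if it is birational to the product of some variety with $\P^1$.
This is necessary for rationality, and it does not follow from unirationality.
For instance, a ruled unirational threefold is rational, so a smooth cubic threefold is not ruled~\cite{CG}.
The purpose of this paper is to show that $\cA_5$ is ruled.

Let $\cR_6$ be the moduli space of pairs $(C,\eta)$, where $C$ is a smooth curve of genus $6$
and $\eta$ is a line bundle of order $2$ on $C$. The {\sf Prym map}
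\begin{equation*}
\Prym\colon\cR_6\to\cA_5
\end{equation*}
is a dominant map of $15$-dimensional varieties.
Its degree is $27$ by Donagi and Smith~\cite{DonagiSmith},
and its monodromy group is the Weyl group $\WE$ by Donagi~\cite{Donagi92}.

The same group appears in our description of the ruling. It has a simple subgroup
$\mathrm{PSp}_4(\mathbf{F}_3)$ of index $2$, the {\sf Burkhardt group}.
This subgroup has two irreducible five-dimensional representations $B$ and $B^\vee$.
The representation of $\WE$ induced from $B$ is $B\oplus B^\vee$,
and the elements outside the Burkhardt group interchange the summands. Let
\begin{equation*}
\Pi=\P(\Sym^2B^\vee)\cong\P^{14}
\end{equation*}
be the space of quadrics in $\P(B)$. The group $\WE$ acts on $\Pi$ birationally.
The Burkhardt group acts linearly. Any other element $g$ takes a smooth quadric in $\P(B)$
to the image of its projectively dual quadric under $g\colon\P(B^\vee)\to\P(B)$. Put
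\begin{equation*}
Z=\Pi/\WE,\qquad Z'=\Pi/\mathrm{W}(\mathrm{D}_5).
\end{equation*}

Here is our main result. To our knowledge, the ruledness of $\cA_5$ was not known before.

\begin{theorem}\label{theorem:ruled}
The moduli space $\cA_5$ is ruled. More precisely, there is a commutative diagram
\begin{equation*}
\xymatrix@C=4em{
\cR_6 \ar@{-->}[r] \ar[d]_{\Prym} & Z'\times\P^1 \ar@{-->}[d]^{\nu\times\mathrm{id}} \\
\cA_5 \ar@{-->}[r] & Z\times\P^1
}
\end{equation*}
in which the horizontal maps are birational and $\nu\colon Z'\dashrightarrow Z$ is the natural map.
\end{theorem}

Thus $\PGL_2(\CC)$ acts birationally on $\cR_6$ and $\cA_5$, compatibly with the Prym map.
The preimage in $\cR_6$ of a general curve of the ruling consists of $27$ rational curves,
each of which maps to it birationally.

Our second result concerns the base of the ruling.

\begin{theorem}\label{theorem:level}
The variety $Z\times\P^4$ is rational. Consequently, so is $\cA_5\times\P^3$.
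\end{theorem}

We do not know how to remove the factor $\P^3$, so these results fall short of the rationality of $\cA_5$.
That would follow from the rationality of $Z$.

Both theorems are deduced from a model of the Galois closure of the Prym map
as a Lagrangian Grassmannian, for which we include a full proof.
The threefolds used to construct this model are known.
Farkas and Verra~\cite{FarkasVerra} dominated $\cR_6$ by a $15$-dimensional linear system of conic bundles,
which can be viewed as divisors in a $\P^2$-bundle over the quintic del Pezzo surface.
Cheltsov, Kuznetsov, and Shramov~\cite{CKS} identified this $\P^2$-bundle with a small resolution
of the double cover of $\P^4$ branched over the Igusa quartic.
They showed that the covering involution pairs off the conic bundles lying over the $\fS_6$-invariant quartics.
We use their description of the bundle, and Proposition~\ref{proposition:tau} applies their pairing to the whole linear system.
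Verra~\cite{Verra20} studied all quartics tangent to the Igusa quartic along a quadric section.
He proved that their period map to $\cA_5$ has degree $36$, its fibers corresponding to double-sixes.

The ruling comes from a one-dimensional torus that acts on the Lagrangian Grassmannian and is normalized by $\WE$.
A priori its orbits only make $\cA_5$ birational to a conic bundle over $Z$.
We show that this conic bundle has a rational section because $\dim B$ is odd.

\smallskip
The paper is organized as follows.
In~\S\ref{section:curves} we attach a Prym curve to a Lagrangian subspace of a ten-dimensional symplectic space.
In~\S\ref{section:symmetries} we find the symmetries that preserve its Prym variety.
In~\S\ref{section:ruling} we construct the ruling and prove Theorems~\ref{theorem:ruled} and~\ref{theorem:level}.

\smallskip
We work over $\CC$. Projective spaces and bundles parameterize lines,
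$\mumu_2=\{\pm1\}$, and $\sim$ denotes birational equivalence.
If a finite group $G$ acts birationally on $X$, then $X/G$ is any variety with function field $\CC(X)^G$.
By {\sf Speiser's lemma} we mean the following form of Hilbert's Theorem~90.
If $G$ acts faithfully on a field $F$ and semilinearly on a finite-dimensional $F$-vector space,
then this space has a basis of invariant vectors.
In particular, if $G$ acts faithfully on $X$ and $E$ is the total space of an equivariant vector bundle of rank $r$ on $X$, then
\begin{equation}\label{eq:no-name}
E/G\sim(X/G)\times\Aff^r.
\end{equation}

\section{Prym curves and Lagrangian subspaces}
\label{section:curves}

\subsection{A symplectic space associated with the quintic del Pezzo surface}
\label{subsection:symplectic}

Let $S$ be the quintic del Pezzo surface. Its automorphism group $\fS_5$ permutes the five conic bundles
$\varphi_i\colon S\to\P^1$. Their fiber classes $c_i$ satisfy
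\begin{equation*}
c_1+\ldots+c_5=-2K_S.
\end{equation*}
For $i\ne j$ the morphism $(\varphi_i,\varphi_j)\colon S\to\P^1\times\P^1$ is birational.
The stabilizer $\fS_4$ of $c_i$ acts on the base of $\varphi_i$ through $\fS_3$, permuting the three singular fibers.
We need the following facts.

\begin{lemma}[{\cite[\S2.2]{CKS}}]\label{lemma:CKS}
There are an irreducible five-dimensional representation $W$ of $\fS_5$ and an $\fS_5$-invariant
subbundle $\cU\subset W\otimes\cO_S$ of rank $3$, with $\det\cU\cong\omega_S$, such that the following hold.
\begin{itemize}
\item[(i)] The natural morphism $\pi\colon\P_S(\cU)\to\P(W)$ is generically finite of degree~$2$.
\item[(ii)] For each $i$ there is a line subbundle $\cL_i\cong\cO_S(-c_i)$ of $\cU$.
The morphism $S\to\P(W)$ that it defines is $\varphi_i$ followed by an isomorphism onto a line $\P(V_i)\subset\P(W)$.
\item[(iii)] The five lines $\P(V_i)$ are pairwise disjoint.
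\end{itemize}
\end{lemma}

The subbundle $\cL_i$ is constructed canonically from $\varphi_i$.
Hence $\fS_5$ permutes the $\cL_i$ and the $V_i$ in the same way as the conic bundles.
Form the external direct sums
\begin{equation*}
V=V_1\oplus\ldots\oplus V_5,\qquad
\Lambda=\cL_1\oplus\ldots\oplus\cL_5\subset V\otimes\cO_S.
\end{equation*}

The group $\fS_4$ has no fixed point on $\P(V_1)$. So $V_1$ is its irreducible two-dimensional representation,
whose determinant is the sign character. Choose a symplectic form $\omega_1$ on $V_1$.
Define a form $\omega_i$ on $V_i$ by $\omega_i=\sgn(g)\,g_*\omega_1$, where $g\in\fS_5$ is any element with $g(1)=i$.
Then $\omega=\omega_1\oplus\ldots\oplus\omega_5$ is a symplectic form on $V$, the subbundle $\Lambda$ is Lagrangian, and
\begin{equation}\label{eq:omega-sign}
g^*\omega=\sgn(g)\,\omega\qquad\text{for all } g\in\fS_5.
\end{equation}

The representation $V$ is induced from $V_1$. By the branching rule it is the sum of the two
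irreducible five-dimensional representations of $\fS_5$. Write
\begin{equation*}
V=V^+\oplus V^-,\qquad v=v^++v^-,
\end{equation*}
where $V^-$ is the kernel of the summation map $V\to W$ and $V^+$ is its invariant complement.
Both summands restrict to the irreducible five-dimensional representation of $\fA_5$,
which has no non-zero invariant skew form. Hence both are Lagrangian.
We identify $V^+$ with $W$ by the summation map, and $V^-$ with $W^\vee$ by $v\mapsto\omega(v,-)$.
Let $\cU^\perp\subset V^-\otimes\cO_S$ be the annihilator of $\cU$.

\begin{lemma}\label{lemma:Lambda}
The projection $V\to W$ induces an exact sequence
\begin{equation*}
0\to\cU^\perp\to\Lambda\to\cU\to0.
\end{equation*}
\end{lemma}
\begin{proof}
The image of $\Lambda$ lies in $\cU$ by Lemma~\ref{lemma:CKS}(ii).
Suppose that it has rank at most $2$ everywhere.
Since $(\varphi_1,\varphi_2)$ is surjective, every line meeting $\P(V_1)$ and $\P(V_2)$ then meets $\P(V_3)$.
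Such lines form a two-dimensional family, while by Lemma~\ref{lemma:CKS}(iii) at most one of them
passes through a given point of $\P(V_3)$. This is a contradiction, so $\Lambda\to\cU$ is generically surjective.

The subbundle $\cU^\perp$ is $\omega$-orthogonal to $\Lambda$. It is therefore a subbundle of $\Lambda$.
We have $\det\cU^\perp\cong\det\cU\cong\omega_S$ and $\det\Lambda\cong\omega_S^{2}$.
Thus $\Lambda/\cU^\perp\to\cU$ is a generically bijective map of vector bundles with isomorphic determinants.
It follows that it is an isomorphism.
\end{proof}

For $x\in S$ and $\lambda,\mu\in\Lambda_x$ put
\begin{equation*}
q_x(\lambda^+,\mu^+)=\omega(\lambda^-,\mu^+).
\end{equation*}
By Lemma~\ref{lemma:Lambda} this is a well-defined bilinear form on $\cU_x$.
It is symmetric since $\omega(\lambda,\mu)=0$. We obtain a section $q\in H^0(S,\Sym^2\cU^\vee)$,
and~\eqref{eq:omega-sign} gives
\begin{equation}\label{eq:q-sign}
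g^*q=\sgn(g)\,q\qquad\text{for all } g\in\fS_5.
\end{equation}

\subsection{Degeneracy curves}
\label{subsection:degeneracy}

Let $\LG(V)$ be the Grassmannian of Lagrangian subspaces of $V$. It has dimension $15$.
For $L\in\LG(V)$ consider the natural map
\begin{equation*}
m_L\colon\Lambda\to(V/L)\otimes\cO_S.
\end{equation*}
Let $\cF_L$ be its cokernel, and let $C_L$ be the zero scheme of $\det m_L\in H^0(S,\omega_S^{-2})$.

For general $L$ the scheme $C_L$ is a smooth curve.
Indeed, the divisor in $\LG(V)$ of subspaces that meet $L$ non-trivially is locally given by the determinant
of a generic symmetric matrix. So it is smooth away from a subset of codimension $3$ in $\LG(V)$.
The scheme $C_L$ is its preimage under the map $x\mapsto\Lambda_x$,
and Kleiman's transversality theorem~\cite{Kleiman} for the group $\Sp(V)$ applies.

The Lagrangian subspaces transversal to $V^-$ are the graphs
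\begin{equation*}
L_Q=\{w+Q(w)\mid w\in W\},\qquad Q\in\Sym^2W^\vee.
\end{equation*}
Let $\LG^\circ\subset\LG(V)$ be the dense open set of those $L=L_Q$ for which $C_L$ is a smooth curve.
This curve is ample, hence connected, and it has genus $6$.
By smoothness $m_L$ has corank $1$ along $C_L$, so $\cF_L$ is a line bundle on $C_L$.

\begin{lemma}\label{lemma:eta}
Let $L=L_Q\in\LG^\circ$ and $C=C_L$. The following assertions hold.
\begin{itemize}
\item[(i)] There is an exact sequence
$0\to\cU\xrightarrow{\ q-Q\ }\cU^\vee\to\cF_L\to0$.
\item[(ii)] One has $H^0(\cF_L)=V/L$, and $h^0(\cF_L(-c_i))=1$ for every $i$.
\item[(iii)] The line bundle $\eta_L=\cF_L\otimes\omega_C^{-1}$ has order $2$.
\end{itemize}
\end{lemma}
\begin{proof}
Identify $V/L$ with $W^\vee$ by $v\mapsto v^--Q(v^+)$.
Then $m_L$ restricts to the tautological embedding on $\cU^\perp$.
The induced map from $\Lambda/\cU^\perp=\cU$ to $(W^\vee\otimes\cO_S)/\cU^\perp=\cU^\vee$ is $q-Q$. This proves~(i).

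Pullback along $\varphi_i$, or along $(\varphi_i,\varphi_j)$ with $i\neq j$, preserves the cohomology of line bundles.
Hence $\cO_S(-c_i)$ and $\cO_S(-c_i-c_j)$ have no cohomology, while $h^1(\cO_S(-2c_i))=1$.
Now use the exact sequence
\begin{equation*}
0\to\Lambda\to(V/L)\otimes\cO_S\to\cF_L\to0
\end{equation*}
and its twist by $-c_i$. They give $H^0(\cF_L)=V/L$ and
$H^0(\cF_L(-c_i))\cong H^1(\Lambda(-c_i))\cong\CC$, which is~(ii).

Dualize the sequence in~(i). Since $q-Q$ is symmetric, we get
\begin{equation*}
\cF_L\cong\mathscr{E}xt^1(\cF_L,\cO_S)\cong\cF_L^{-1}\otimes\cO_C(C).
\end{equation*}
By adjunction $\omega_C\cong\omega_S^{-1}\vert_C$, so that $\cO_C(C)\cong\omega_C^2$. Hence $\eta_L^2\cong\cO_C$.
Finally, $\eta_L$ is non-trivial because $h^0(\cF_L)=5$ and $h^0(\omega_C)=6$.
\end{proof}

We have constructed a rational map
\begin{equation*}
f\colon\LG(V)\dashrightarrow\cR_6,\qquad L\mapsto(C_L,\eta_L).
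\end{equation*}
Let $\mumu_2^5$ act on $V$ by changing the signs of the summands $V_i$. It preserves $\omega$ and $\Lambda$.
So $f$ is invariant under $\mumu_2^5\rtimes\fS_5$.
Denote the image of this group in $\PGL(V)$ by $H$. Its order is $16\cdot120=1920$.
Note that every line in $V$ is an intersection of Lagrangian subspaces.
Therefore any subgroup of $\PGL(V)$ that preserves $\LG(V)$ acts on it faithfully.

\begin{lemma}\label{lemma:fibers}
Suppose that $L,L'\in\LG^\circ$ satisfy $C_L=C_{L'}$ and $\eta_L\cong\eta_{L'}$.
Then $L$ and $L'$ lie in the same $\mumu_2^5$-orbit.
\end{lemma}
\begin{proof}
Identify $\cF_L$ and $\cF_{L'}$ with one sheaf $\cF$.
By Lemma~\ref{lemma:eta}(ii) we have surjections $a,a'\colon V\to H^0(\cF)$ with kernels $L$ and $L'$.
The corresponding maps $V_i\otimes\cO_S\to\cF$ vanish on $\cL_i$.
So they factor through $(V_i\otimes\cO_S)/\cL_i\cong\cO_S(c_i)$.
They are non-zero, since $V_i$ is not isotropic, and they are proportional, since $h^0(\cF(-c_i))=1$.
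Thus $a'=a\circ t$, where $t$ acts on each $V_i$ by a non-zero scalar $t_i$. In particular, $L=t(L')$.

For $u,v\in L'$ we have $\omega(t^2u,v)=\omega(tu,tv)=0$. As $L'$ is Lagrangian, this gives $t^2(L')\subset L'$.
Suppose that $t^2$ is not a scalar. Then there is a non-trivial partition $\{1,\ldots,5\}=I\sqcup J$ such that
$L'$ is the direct sum of Lagrangian subspaces of $\bigoplus_{i\in I}V_i$ and $\bigoplus_{j\in J}V_j$.
The map $m_{L'}$ splits accordingly.
So $C_{L'}$ is a sum of effective divisors of classes $\sum_{i\in I}c_i$ and $\sum_{j\in J}c_j$,
which is impossible for a smooth connected curve.
Hence $t^2$ is a scalar, and $t$ is proportional to an element of $\mumu_2^5$.
\end{proof}

\begin{proposition}\label{proposition:R6}
The map $f$ is dominant, and it identifies $\CC(\cR_6)$ with $\CC(\LG(V))^H$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lemma:fibers} the map $L\mapsto C_L$ from $\LG^\circ$ to $|-2K_S|\cong\P^{15}$ has finite fibers,
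so it is dominant. By~\cite{ShepherdBarron} the natural map $|-2K_S|/\fS_5\dashrightarrow\cM_6$ is birational.
Moreover, a general curve of genus $6$ has no non-trivial automorphisms.

Suppose that $L$ and $L'$ lie in a sufficiently small $H$-invariant dense open subset of $\LG^\circ$, and that $f(L)=f(L')$.
After translating $L'$ by an element of $\fS_5$ we then have $C_L=C_{L'}$ and $\eta_L\cong\eta_{L'}$.
By Lemma~\ref{lemma:fibers} the map $\LG(V)/H\dashrightarrow\cR_6$ is injective on a dense open set.
Both varieties are irreducible of dimension $15$, so the map is birational.
\end{proof}

\section{Symmetries of the Prym map}
\label{section:symmetries}

In this section we study the composition
\begin{equation*}
\Phi=\Prym\circ f\colon\LG(V)\dashrightarrow\cA_5.
\end{equation*}
We will use the following result.

\begin{theorem}[{\cite{DonagiSmith}, \cite[\S4]{Donagi92}}]\label{theorem:Donagi}
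The Prym map $\cR_6\to\cA_5$ is generically finite of degree $27$.
Its monodromy group is $\WE$, acting on a general fiber as on the $27$ lines of a cubic surface.
\end{theorem}

The stabilizer $\mathrm{W}(\mathrm{D}_5)$ of a line is a maximal subgroup of $\WE$.
So there are no fields strictly between $\CC(\cA_5)$ and $\CC(\cR_6)$.
Also, by Proposition~\ref{proposition:R6} the map $\Phi$ is dominant of degree
\begin{equation}\label{eq:degree}
27\cdot1920=51840=|\WE|.
\end{equation}

\subsection{Conic bundles and an extra involution}

For $L=L_Q\in\LG^\circ$ let
\begin{equation*}
X_Q=\{q=Q\}\subset\P_S(\cU).
\end{equation*}
By Lemma~\ref{lemma:eta}(i) this is a conic bundle over $S$ whose discriminant is the smooth curve $C=C_L$.
In particular, $X_Q$ is a smooth irreducible threefold.

\begin{lemma}\label{lemma:IJ}
The intermediate Jacobian of $X_Q$ is isomorphic to $\Phi(L_Q)$ as a principally polarized abelian variety.
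\end{lemma}
\begin{proof}
The kernel $\mathscr{K}$ of the form $q-Q$ on $\cU\vert_C$ is dual to its cokernel $\cF_L$.
The form induces a non-degenerate $\cO_C$-valued quadratic form on the rank $2$ bundle $\cU\vert_C/\mathscr{K}$.
The components of the singular fibers of $X_Q$ correspond to the isotropic lines of the latter form.
So the double cover of $C$ that parameterizes them is given by the line bundle
\begin{equation*}
\det(\cU\vert_C/\mathscr{K})\cong\omega_S\vert_C\otimes\cF_L\cong\eta_L.
\end{equation*}
This cover is connected, so the conic bundle is standard.
The intermediate Jacobian of a standard conic bundle over a rational surface
is the Prym variety of this cover, see~\cite{Beauville,Shokurov}.
\end{proof}

Define an involution of $V$ by
\begin{equation*}
\tau(v^++v^-)=v^+-v^-.
\end{equation*}
It satisfies $\tau^*\omega=-\omega$. Hence it acts on $\LG(V)$, and $\tau(L_Q)=L_{-Q}$.

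\begin{proposition}\label{proposition:tau}
One has $\Phi\circ\tau=\Phi$. The image of $\tau$ in $\PGL(V)$ does not lie in~$H$.
\end{proposition}
\begin{proof}
Let $\Omega\subset\P(W)$ be a dense open set over which the morphism $\pi$ of Lemma~\ref{lemma:CKS}(i)
is an \'etale double cover. Let $\iota$ be the covering involution of $\pi^{-1}(\Omega)$.
Regard $q$ as a section of $\pi^*\cO_{\P(W)}(2)$.
The trace map $\pi_*\cO_{\P_S(\cU)}\to\cO_{\P(W)}$ shows that $q+\iota^*q$ is the pullback of a quadratic form on $W$.
By~\eqref{eq:q-sign} the group $\fS_5$ acts on this form by the sign character.
But $W$ is irreducible under $\fA_5$, so every $\fA_5$-invariant quadratic form on it
is a multiple of the $\fS_5$-invariant one. Therefore
\begin{equation*}
\iota^*q=-q.
\end{equation*}
It follows that $\iota$ maps $X_Q\cap\pi^{-1}(\Omega)$ isomorphically onto $X_{-Q}\cap\pi^{-1}(\Omega)$.

Let $Q$ be general. The discriminants of $X_Q$ and $X_{-Q}$ are then general members of $|-2K_S|$.
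So neither threefold is among the finitely many prime divisors contained in the complement of $\pi^{-1}(\Omega)$.
Hence $X_Q\sim X_{-Q}$.
By~\cite[\S3]{CG} their intermediate Jacobians have the same indecomposable factors, apart from Jacobians of curves.
Since $\Phi$ is dominant, both $\Phi(L_Q)$ and $\Phi(L_{-Q})$ are indecomposable and are not Jacobians.
By Lemma~\ref{lemma:IJ} they are isomorphic.

Suppose that $\tau$ is proportional to some $h\in\mumu_2^5\rtimes\fS_5$.
Then $h$ commutes with $\fS_5$, because $\tau$ does.
This forces $h=\pm1$, whereas $\tau$ is not a scalar.
\end{proof}

\subsection{Two distinguished Lagrangian subspaces}

Let $\Gamma\subset\PGL(V)$ be the group generated by $H$ and $\tau$.

\begin{proposition}\label{proposition:Galois}
One has $\CC(\LG(V))^\Gamma=\CC(\cA_5)$.
There is an isomorphism $\Gamma\cong\WE$ that takes $H$ to $\mathrm{W}(\mathrm{D}_5)$.
\end{proposition}
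\begin{proof}
The group $\Gamma$ acts faithfully on $\CC(\LG(V))$, and by Proposition~\ref{proposition:tau}
it fixes the subfield $\CC(\cA_5)$. So it is finite. Since $\Gamma\neq H$, we have
\begin{equation*}
\CC(\cA_5)\subset\CC(\LG(V))^\Gamma\subsetneq\CC(\LG(V))^H=\CC(\cR_6).
\end{equation*}
By Theorem~\ref{theorem:Donagi} the first inclusion is an equality.
Thus $\CC(\LG(V))$ is a Galois extension of $\CC(\cA_5)$, and it contains the Galois closure of $\CC(\cR_6)$.
By~\eqref{eq:degree} it coincides with this Galois closure.
\end{proof}

Let $\Gamma_0\cong\mathrm{PSp}_4(\mathbf{F}_3)$ be the simple subgroup of index $2$ in $\Gamma$.
It is the only non-trivial proper normal subgroup of $\Gamma$.

\begin{proposition}\label{proposition:Burkhardt}
The action of $\Gamma$ on $\P(V)$ lifts to a linear action on $V$ with the following properties.
\begin{itemize}
\item[(i)] The group $\Gamma_0$ preserves $\omega$, and $\Gamma=\Gamma_0\rtimes\langle\tau\rangle$.
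\item[(ii)] One has $V=B\oplus B'$, where $B$ and $B'$ are Lagrangian subspaces
that afford the two irreducible five-dimensional representations of $\Gamma_0$.
\item[(iii)] The involution $\tau$ interchanges $B$ and $B'$.
\end{itemize}
\end{proposition}
\begin{proof}
Every element of $\Gamma$ has two representatives in $\Sp(V)$.
Let $\widetilde\Gamma_0\subset\widetilde\Gamma\subset\Sp(V)$ be the preimages of $\Gamma_0$ and $\Gamma$.

The subspaces $V_i$ are the isotypic components for $\mumu_2^5$.
They are permuted transitively by $\fS_5$, and each is irreducible under its stabilizer.
So $V$ is irreducible under $\widetilde\Gamma$.
Its restriction to the subgroup $\widetilde\Gamma_0$ of index $2$ is therefore either irreducible,
or a sum of two non-isomorphic irreducible representations of dimension $5$
that are interchanged by $\widetilde\Gamma\setminus\widetilde\Gamma_0$.

The universal central extension of $\Gamma_0$ is $\Sp_4(\mathbf{F}_3)$.
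It maps to $\widetilde\Gamma_0$, and its image generates $\widetilde\Gamma_0$ together with $-1$.
By~\cite[p.~26]{Atlas} the group $\Sp_4(\mathbf{F}_3)$ has two irreducible representations of dimension $5$
and two of dimension $10$. All four factor through $\Gamma_0$, and none of them is self-dual.
Since $V$ is self-dual, it is the sum of the two five-dimensional representations $B$ and $B'$.
They are isotropic, because they are not self-dual.

In particular, the commutator subgroup of $\widetilde\Gamma_0$ maps isomorphically onto $\Gamma_0$.
We identify these two groups. Every involution in $\Gamma_0$ now has a symplectic representative of order $2$.
The symplectic representatives of $\tau$ are $\pm\sqrt{-1}\,\tau$, and they have order $4$.
Thus $\tau\notin\Gamma_0$, and so $\tau$ interchanges $B$ and $B'$.
Finally, the linear involution $\tau$ normalizes $\widetilde\Gamma_0$, and hence its commutator subgroup.
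This gives the linear action of $\Gamma_0\rtimes\langle\tau\rangle=\Gamma$.
\end{proof}

\section{The ruling}
\label{section:ruling}

\subsection{A torus action}

Identify $B'$ with $B^\vee$ by means of $\omega$.
The Lagrangian subspaces transversal to both $B$ and $B'$ are the graphs of non-degenerate symmetric maps
$A\colon B\to B'$. So
\begin{equation*}
\CC(\LG(V))=\CC(\Sym^2B^\vee).
\end{equation*}
This chart is different from the one used in~\S\ref{subsection:degeneracy}.
The group $\Gamma_0$ acts on it linearly.
The involution $\tau$ takes $b+Ab$ to $\tau Ab+\tau b$, so it acts by
\begin{equation}\label{eq:inversion}
A\mapsto\tau A^{-1}\tau.
\end{equation}

The torus $\CC^*$ acts on the chart by $A\mapsto tA$.
This action commutes with $\Gamma_0$, and $\tau$ conjugates $t$ to $t^{-1}$.
Hence the action of $\Gamma$ descends to a birational action on $\Pi=\P(\Sym^2B^\vee)$.
Since $A^{-1}$ is the equation of the dual quadric, this is the action described in~\S\ref{section:intro}.
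It is non-trivial on $\Gamma_0$, and therefore it is faithful.

Put $F=\CC(\Pi)$. For $k\in\mathbb{Z}$ let $F_k\subset\CC(\LG(V))$ be the space of rational functions
that are homogeneous of degree $k$ in $A$. Each $F_k$ is a one-dimensional vector space over $F=F_0$,
and every non-zero element of $F_1$ generates $\CC(\LG(V))$ over $F$.
The group $\Gamma_0$ preserves $F_k$, while $\tau(F_k)=F_{-k}$.

\begin{lemma}\label{lemma:u}
There is a non-zero $\Gamma_0$-invariant function $u\in F_1$ such that $\tau(u)=u^{-1}$.
\end{lemma}
\begin{proof}
Consider the function
\begin{equation*}
\delta(A)=\det(\tau A\colon B\to B).
\end{equation*}
It lies in $F_5$. It is $\Gamma_0$-invariant, because the simple group $\Gamma_0$ acts on $B$ and on $B'$ with determinant $1$.
The transformation~\eqref{eq:inversion} replaces $\tau A$ by $A^{-1}\tau=(\tau A)^{-1}$.
Hence $\tau(\delta)=\delta^{-1}$.

By Speiser's lemma there is a non-zero $\Gamma_0$-invariant function $y\in F_1$.
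The function $\tau(y)\in F_{-1}$ is also $\Gamma_0$-invariant, since $\Gamma_0$ is normal.
The quotient $\tau(y)/y$ lies in $F_{-2}$ and is inverted by $\tau$. So the function
\begin{equation*}
u=\delta\cdot\left(\frac{\tau(y)}{y}\right)^2\in F_1
\end{equation*}
has the required properties.
\end{proof}

\begin{proposition}\label{proposition:product}
There is a $\Gamma$-invariant function $z$, transcendental over $F$, such that $\CC(\LG(V))=F(z)$.
\end{proposition}
\begin{proof}
As $\Gamma$ acts faithfully on $F$, the extension $F^{\Gamma_0}/F^\Gamma$ is quadratic.
Choose a non-zero $\varepsilon\in F^{\Gamma_0}$ with $\tau(\varepsilon)=-\varepsilon$, and put
\begin{equation*}
z=\varepsilon\cdot\frac{u-1}{u+1}.
\end{equation*}
Both factors are $\Gamma_0$-invariant, and both change sign under $\tau$.
Hence $z$ is $\Gamma$-invariant. Clearly, $F(z)=F(u)=\CC(\LG(V))$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:ruled}}

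By Proposition~\ref{proposition:product} we have $\CC(\LG(V))^G=F^G(z)$ for every subgroup $G\subset\Gamma$.
Apply this to $G=\Gamma$ and to $G=H$.
By Propositions~\ref{proposition:R6} and~\ref{proposition:Galois}, the inclusion
$\CC(\cA_5)\subset\CC(\cR_6)$ induced by the Prym map becomes
\begin{equation*}
F^\Gamma(z)\subset F^H(z).
\end{equation*}
Since $F^\Gamma=\CC(Z)$ and $F^H=\CC(Z')$, this is the assertion of the theorem.
\qed

\begin{remark}
In the notation of the proof of Lemma~\ref{lemma:u}, the generic fiber of $\cA_5\dashrightarrow Z$
is birational to the conic of the quaternion algebra $(\varepsilon^2,\,y\tau(y))$ over $\CC(Z)$.
The determinant shows that the fifth power of $y\tau(y)$ is a norm from $F^{\Gamma_0}$.
This splits the algebra because $5$ is odd.
\end{remark}

\subsection{Proof of Theorem~\ref{theorem:level}}

Put $R=\P(B)\times\P(B')$. The group $\Gamma$ acts on $R$ faithfully, with $\tau$ interchanging the factors.
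Consider the variety
\begin{equation*}
I=\big\{([A],[b],[Ab])\ \big|\ A\text{ is non-degenerate},\ [b]\in\P(B)\big\}\subset\Pi\times R.
\end{equation*}
It is $\Gamma$-invariant, since $b$ and $Ab$ are the two components of a vector in the graph of $A$.
We compute $I/\Gamma$ using each of the two projections.

\begin{lemma}\label{lemma:first-projection}
One has $I/\Gamma\sim Z\times\P^4$.
\end{lemma}
\begin{proof}
The generic fiber of $I\to\Pi$ is the projective space $\P(B)_F$, and $\Gamma$ acts on it semilinearly.
It descends to a four-dimensional Severi--Brauer variety over $F^\Gamma$, whose Brauer class is killed by $5$.
The action of $\Gamma_0$ lifts to $B\otimes F$. So by Speiser's lemma this class splits over the
quadratic extension $F^{\Gamma_0}$, and it is also killed by $2$. Hence it is trivial.
\end{proof}

Let $\cN=\cO(-1,0)\oplus\cO(0,-1)\subset V\otimes\cO_R$ be the $\Gamma$-invariant subbundle
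whose fiber at $([b],[b'])$ is spanned by $b$ and $b'$.

\begin{lemma}\label{lemma:second-projection}
One has $I/\Gamma\sim(R/\Gamma)\times\Aff^{10}$.
\end{lemma}
\begin{proof}
By Speiser's lemma $\cN$ has a non-zero $\Gamma$-invariant rational section $n$.
Write $n=n_B+n_{B'}$. The involution $\tau$ interchanges the two components, so both are non-zero.

Let $r=([b],[b'])\in R$ be a general point. The fiber of $I$ over $r$ consists of the classes
of non-degenerate symmetric maps $A$ such that $Ab$ is proportional to $b'$. It is non-empty.
Each such class has exactly one representative with $An_B(r)=n_{B'}(r)$,
that is, exactly one whose graph contains $n(r)$.
Conversely, every Lagrangian subspace that contains $n(r)$ and is transversal to $B$ and $B'$ arises in this way.
Since $n$ is invariant, $I$ is $\Gamma$-equivariantly birational over $R$ to
\begin{equation*}
\{(r,L)\mid n(r)\in L\}.
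\end{equation*}
This is the bundle of Lagrangian Grassmannians of the rank $8$ bundle $n^\perp/\langle n\rangle$,
defined over an invariant dense open subset of $R$.

By Speiser's lemma the generic fiber of $n^\perp/\langle n\rangle$ descends to an
eight-dimensional vector space over $K=\CC(R)^\Gamma$.
Choose a non-zero $\varepsilon'\in\CC(R)^{\Gamma_0}$ with $\tau(\varepsilon')=-\varepsilon'$.
The form $\varepsilon'\omega$ is $\Gamma$-invariant, so it descends to a symplectic form on this space.
Thus the generic fiber of $I/\Gamma\dashrightarrow R/\Gamma$ is birational to the Lagrangian Grassmannian
of an eight-dimensional symplectic space over $K$. The latter contains $\Aff^{10}_K$ as a dense open subset.
\end{proof}

\begin{lemma}\label{lemma:R}
The variety $(R/\Gamma)\times\Aff^8$ is rational.
\end{lemma}
\begin{proof}
The total space of $\cN$ maps birationally and equivariantly to $V$.
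So $V/\Gamma\sim(R/\Gamma)\times\Aff^2$ by~\eqref{eq:no-name}.
Let $\mathfrak{h}$ be the six-dimensional reflection representation of $\Gamma\cong\WE$.
Applying~\eqref{eq:no-name} to the two projections of $V\oplus\mathfrak{h}$, we get
\begin{equation*}
(R/\Gamma)\times\Aff^8\sim(V/\Gamma)\times\Aff^6\sim(V\oplus\mathfrak{h})/\Gamma
\sim(\mathfrak{h}/\Gamma)\times\Aff^{10}.
\end{equation*}
By Chevalley's theorem $\mathfrak{h}/\Gamma\cong\Aff^6$.
\end{proof}

Lemmas~\ref{lemma:first-projection}, \ref{lemma:second-projection}, and~\ref{lemma:R} show that
$Z\times\P^4$ is rational. By Theorem~\ref{theorem:ruled} we have
\begin{equation*}
\cA_5\times\P^3\sim Z\times\P^1\times\P^3\sim Z\times\P^4,
\end{equation*}
and Theorem~\ref{theorem:level} follows.
\qed

\end{document}
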